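\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathtools, a4wide}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
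\newtheorem{remark}[theorem]{Remark}

\title[CM cycles and periods of meromorphic modular forms]{Non-vanishing of CM cycles and periods of meromorphic modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no level one Hecke component of a CM cycle vanishes. For every cuspidal eigenform $f$ for $\SL_2(\Z)$ and every CM point, the $f$-component of the $2$-adic Abel--Jacobi image of the associated cycle on a Kuga--Sato variety is non-zero. The same holds for the sum of two cycles in one genus. There is no restriction on the weight or the discriminant. The main step is a rigidity theorem for Hecke eigenfunctions on a $2$-adic sphere. As an application we show that, under Grothendieck's period conjecture, the rationality theorem of L\"obrich and Schwagenscheidt accounts for all algebraic relations between the odd periods of the meromorphic modular form attached to any positive definite binary quadratic form.
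\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Meromorphic modular forms and CM cycles}
In 1984, Kohnen and Zagier \cite{KZ} constructed cusp forms with rational periods by summing $Q(z,1)^{-k}$ over classes of indefinite binary quadratic forms. For the class $[P]$ of a positive definite integral form of discriminant $d<0$ and $k\geq 2$, the corresponding sum
\[
f_{k,P}(z):=\frac{|d|^{k-\frac12}}{\pi}\sum_{Q\in[P]}Q(z,1)^{-k}
\]
is a meromorphic modular form of weight $2k$ for $\SL_2(\Z)$, see \cite{Be}. Its poles are the translates of the root $\tau_P$ of $P(z,1)$ in the upper half-plane. L\"obrich and Schwagenscheidt \cite{LS} used locally harmonic Maass forms to compute the periods
\[
r_n(f_{k,P}):=\int_0^\infty f_{k,P}(iy)y^n\,dy\qquad(0\leq n\leq 2k-2),
\]
taken as principal values if necessary. Let $R_n$ be the cusp form which represents $r_n$ on the space $S_{2k}$ of level one cusp forms, with respect to the Petersson product. They proved in \cite[Theorem 1.5]{LS} that, for $c_n\in\Q$,
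\begin{equation}\label{LSrel}
\sum_{n\text{ odd}}c_nR_n=0\quad\Longrightarrow\quad\sum_{n\text{ odd}}c_nr_n(f_{k,P})\in\Q.
\end{equation}
Thus all odd periods are rational if $S_{2k}=0$. Their numerical values in weight $12$ suggest that nothing more is true, and one would like to know whether this is so for all $k$ and $P$.

Behind this lies a question about algebraic cycles. Let $\cW$ be the Kuga--Sato variety of dimension $2k-1$ over $X_1(5)$, see \cite{Scholl, BDP}. The level $5$ only serves to obtain a fine moduli space. Put $E_P:=\C/(\Z\tau_P+\Z)$. The \emph{CM cycle} $Z_P$ lies in a fibre $E_P^{2k-2}$ of $\cW$. It is the image of $(\Gamma_{\sqrt d}-\Gamma_{-\sqrt d})^{k-1}$ under Scholl's projector, where $\Gamma$ denotes the graph of an endomorphism. It is homologically trivial of codimension $k$, and $f_{k,P}$ plays the role of a differential of the third kind with residue $Z_P$, compare \cite{ABS}. If a Hecke component of $Z_P$ vanished, then the periods of $f_{k,P}$ would satisfy an extra relation.

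Many linear combinations of CM cycles of different discriminants do vanish, by Du's recent higher weight Gross--Kohnen--Zagier theorem \cite{Du}. In the other direction, the known non-vanishing theorems either fix the weight and take the conductor of $P$ large \cite{Schoen, CH, Lil}, or assume that a complex or $p$-adic $L$-value is non-zero \cite{Zh, BDP, AI}.

\subsection{Non-vanishing of CM cycles}
Fix embeddings of $\Qb$ into $\C$ and $\Qb_2$. Let $f=\sum a_nq^n\in S_{2k}$ be a normalized eigenform and let $V_f$ be its Galois representation over $\Qb_2$, realized in the cohomology of $\cW$. Let
\[
z_f(P)\in\varinjlim_L H^1(L,V_f(k))
\]
be the $f$-component of the \'etale Abel--Jacobi image of $Z_P$, where $L$ runs through the number fields. Our main result is the following.

\begin{theorem}\label{main}
Let $f\in S_{2k}$ be any normalized eigenform. Let $P$ and $Q$ be primitive positive definite forms of any discriminant which lie in the same genus. Then
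\[
z_f(P)+z_f(Q)\neq 0.
\]
In particular, $z_f(P)\neq0$ for all $f$ and all $P$.
\end{theorem}

\begin{corollary}\label{griff}
If $k=6$ or $k\geq 8$, then every CM cycle $Z_P$ has infinite order modulo algebraic equivalence.
\end{corollary}

Both statements are proved in Section~\ref{secmain}. The closest earlier result is Jin's proof \cite{Jin} that $L(f,k)\neq0$ for all eigenforms $f\in S_{2k}$ with $k$ even. From it we take the idea of treating all eigenforms at once through their congruences at $2$ and the operators $T_3$ and $T_5$, whose special role goes back to Nicolas and Serre \cite{NS}. Jin works with Fourier expansions. In our problem these only reach the points which are ordinary at $2$. The supersingular points require a different tool, which we now describe.

\subsection{Hecke eigenfunctions on a $2$-adic sphere}
Let $\cO$ be the Hurwitz order in the Hamilton quaternions, with imaginary units $e_1,e_2,e_3$ and norm $N$. We identify pure quaternions with vectors and write $\rho_\alpha$ for the rotation $\xi\mapsto\alpha\xi\alpha^{-1}$. For $n\equiv1,2,3,5,6\pmod 8$ we consider the sphere and the group
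\[
\mathcal{S}_n:=\{\xi\in\Z_2^3:\xi_1^2+\xi_2^2+\xi_3^2=n\},\qquad U:=\{\rho_{1+2v}:v\in\Z_2^3\}.
\]
As in \cite{LPS}, the Hecke operator $T_\ell$ for odd $\ell$ is the formal sum of the $\rho_\alpha$ with $\alpha\in(1+2\cO)/\{\pm1\}$ of norm $\ell$. For $T_3$ these are the four elements $e_1\pm e_2\pm e_3$, and for $T_5$ the six elements $1\pm2e_j$. We put $T_\ell\Psi(\xi):=\sum\Psi(\rho_\alpha\xi)$.

\begin{proposition}\label{sphere}
Let $\Psi:\mathcal{S}_n\to\C_2$ be continuous, not identically zero, and invariant under all signed permutations of the coordinates. Suppose that
\[
T_3\Psi=\lambda_3\Psi,\quad T_5\Psi=\lambda_5\Psi,\qquad\text{where}\quad \lambda_3\equiv4\ (\mathrm{mod}\ 8),\quad \lambda_5\equiv6\ (\mathrm{mod}\ 32).
\]
Then $\Psi$ has no zeros, and $\Psi(g\xi)/\Psi(\xi)\equiv1\pmod 4$ for all $\xi\in\mathcal{S}_n$ and $g\in U$.
\end{proposition}

The proof is given in Section~\ref{secsphere}. We will apply the proposition to a function which interpolates the $2$-adic logarithms of the classes $z_f(P)$.

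\subsection{Algebraic relations between periods}
Grothendieck's period conjecture does not by itself say whether a given period is transcendental, since one still has to show that the relevant motive does not split. For the odd periods of $f_{k,P}$, Theorem~\ref{main} supplies exactly this.

\begin{theorem}\label{periods}
Assume Grothendieck's period conjecture for mixed motives. Let $P$ be any positive definite form and let $k\geq2$.
\begin{enumerate}
\item The periods $r_n(f_{k,P})$ with $n$ odd generate a field of transcendence degree $\dim S_{2k}$. The fields obtained for different $k$ are algebraically independent.
\item The ideal of algebraic relations over $\Qb$ between these periods is generated by the linear relations \eqref{LSrel}.
\end{enumerate}
In particular, if $c_n\in\Qb$ and $\sum_{n\text{ odd}}c_nR_n\neq0$, then $\sum_{n\text{ odd}}c_nr_n(f_{k,P})$ is transcendental.
\end{theorem}

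\begin{example}
Let $k=6$ and $P=[1,1,1]$. The table in \cite{LS} gives $r_1\approx-8.36729$, $r_3\approx0.89204$ and $r_5\approx-0.48637$. By \eqref{LSrel} the numbers $25r_1-48r_3$ and $48r_3-60r_5$ are rational; numerically they are $-252$ and $72$. Under the period conjecture, Theorem~\ref{periods} shows that $r_1$, $r_3$ and $r_5$ are transcendental, and that this remains true for every other $P$.
\end{example}

\begin{remark}
Theorem~\ref{periods} is the only conditional statement in this paper. A proof of a form of the period conjecture was announced by OpenAI in December 2026; see the account in \cite{Xi}. We have not examined it, so we keep the conjecture as a hypothesis. We also leave open the even periods with $0<n<2k-2$. They are governed by a difference of two CM cycles, which can vanish.
\end{remark}

Section~\ref{secprelim} collects the background on Abel--Jacobi classes and the congruences that we need. The three sections after it contain the proofs.

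\section{Preliminaries}\label{secprelim}

Throughout, $f\in S_{2k}$ is a normalized eigenform, and
\[
w:=2k-2,\qquad \lambda_\ell:=\ell^{1-k}a_\ell .
\]
Congruences are taken in the ring of integers of $\C_2$, and $|2|=\frac12$.

\subsection{Abel--Jacobi classes}
Let $Y$ be the moduli stack of elliptic curves over $\Q$, and let $\cV$ be the local system with fibres $\cV_E=\Sym^wH^1(E,\Qb_2)$. Then $V_f$ is the $f$-eigenspace in $H^1(Y_{\Qb},\cV)$, or equivalently in $H^1_c(Y_{\Qb},\cV)$. Since $H^0(Y_{\Qb},\cV)=0$, the Hochschild--Serre sequence gives
\[
H^1(Y,\Hom(V_f,\cV))\cong\Hom_{\Gal(\Qb/\Q)}\big(V_f,H^1(Y_{\Qb},\cV)\big).
\]
Let $\kappa_f$ be the class which corresponds to the inclusion. It is a Hecke eigenvector. Hence its specializations $\kappa_f(E)\in H^1(L,\Hom(V_f,\cV_E))$ satisfy, for $L$ large enough and every prime $\ell$,
\begin{equation}\label{kappahecke}
\sum_C\varphi_C^*\kappa_f(E/C)=a_\ell\,\kappa_f(E).
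\end{equation}
Here $C$ runs through the subgroups of order $\ell$ and $\varphi_C:E\to E/C$ is the projection. If $x$ is a point of $Y_1(5)$ above $E$, then $\pm\kappa_f(E)$ is the class of the pullback to $V_f$ of the extension
\begin{equation}\label{ext}
0\to\cV_E\to H^1_c(Y_1(5)_{\Qb}\setminus\{x\},\cV)\to H^1_c(Y_1(5)_{\Qb},\cV)\to0.
\end{equation}

Let $E$ have CM by $K\subset\Qb$, where $\End(E)\otimes\Q$ is identified with $K$ through its action on differentials. Then $H^1(E)$ is the sum of two eigenlines for $K$, whose tensor product is $\bigwedge^2H^1(E)=\Qb_2(-1)$. Projection to the $(k-1)$-th power of this product defines a map $p_E:\cV_E\to\Qb_2(1-k)$, and we put
\[
z_f(E):=p_E\,\kappa_f(E)\in H^1(L,V_f^\vee(1-k))=H^1(L,V_f(k)).
\]
The Abel--Jacobi map is defined by the Gysin sequence dual to \eqref{ext}, see \cite[Section 3]{BDP}. So $z_f(E_P)$ equals $z_f(P)$ up to a non-zero factor which depends only on $k$ and $d$. An isogeny of degree $\ell$ acts on $\bigwedge^2H^1$ by $\ell$. We therefore have
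\begin{equation}\label{zhecke}
\sum_Cz_f(E/C)=\lambda_\ell\,z_f(E),\qquad \sigma z_f(E)=z_f(E^\sigma)\quad(\sigma\in\Gal(\Qb/K)).
\end{equation}

\subsection{Coleman primitives}
We write $\langle\,,\rangle$ for the cup product on $H^1_{\mathrm{dR}}(E)$ and $\nabla$ for the Gauss--Manin connection. The following lemma is standard, see \cite{Co} and \cite[Section 3]{BDP}. We include the argument because we need it over ramified fields.

\begin{lemma}\label{coleman}
To each elliptic curve $E$ over $\Qb_2$ with good reduction one can attach an element $F(E)\in\Sym^wH^1_{\mathrm{dR}}(E)$ with the following properties.
\begin{enumerate}
\item We have $\sum_C\varphi_C^*F(E/C)=a_\ell F(E)$.
\item On each residue disc, $F$ is rigid analytic and
\[
\nabla F=\omega_f:=f(E,\omega)\,\omega^w\otimes\langle\omega,\nabla\omega\rangle,
\]
where $\omega$ is any generator of the Hodge line.
\item For $E$ with CM by $K$, choose eigenvectors $\omega,\eta$ for $K$ with $\omega$ in the Hodge line and $\langle\omega,\eta\rangle=1$. Let $\Phi(E)$ be the coefficient of $\omega^{k-1}\eta^{k-1}$ in $F(E)$. Then every linear relation between the $z_f(E)$ also holds between the $\Phi(E)$.
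\end{enumerate}
\end{lemma}

\begin{proof}
Let $L/\Q_2$ be finite and let $x\in Y_1(5)(\cO_L)$ lie above $E$. The variety $\cW$ is smooth and proper over $\cO_L$ \cite[Appendix]{BDP}, and its fibre $\cW_x$ is a smooth divisor. Our extension of $V_f$ by $\cV_E$ is cut out of $H^{w+1}_c(\cW\setminus\cW_x)$. By the crystalline comparison theorem \cite{Fa, Ya} it is crystalline, and its Frobenius module is cut out of the rigid cohomology with compact support of the special fibre.

The Frobenius weights of $\cV_E$ and $V_f$ are $w$ and $w+1$. So there is a unique Frobenius equivariant splitting, which gives a lift of the class of $\omega_f$. A second lift is the unique one in the $(w+1)$-th step of the Hodge filtration. We define $F(E)$ to be the difference of the two lifts. This construction is linear in the extension class and functorial in the subobject $\cV_E$. Thus (1) follows from \eqref{kappahecke}, and (3) follows by applying $p_E$.

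Let $\cD$ be the residue disc of $x$. By definition, the rigid cohomology above is the de Rham cohomology of $\cW^{\mathrm{an}}$ relative to the preimage of $\cD$. Its Frobenius depends only on the special fibre. The lifts of the class of $\omega_f$ correspond to the analytic primitives of $\omega_f$ on $\cD$. Hence the Frobenius lift is a primitive $F_\cD$ which is independent of $x$. The Hodge lift is the primitive which vanishes at $x$. It follows that $F(E)=F_\cD(x)$, which proves (2).
\end{proof}

\subsection{The supersingular disc}\label{secss}
Let $E_0/\F_4$ be the supersingular curve with $\End(E_0)=\cO$, and let $\cD$ be the disc of its deformations. The unit group of $\cO_2:=\cO\otimes\Z_2$ acts continuously on $\cD$. If $\alpha\in\cO$ has odd norm, then $\alpha E=E/C$, where $C$ lifts $\ker\alpha$. The connection $\nabla$ identifies all $H^1_{\mathrm{dR}}(E)$ for $E\in\cD$ with $\mathbb{D}\otimes\Qb_2$, where $\mathbb{D}=H^1_{\mathrm{cris}}(E_0)$. The \emph{period map}, which sends $E$ to its Hodge line, is equivariant and \'etale \cite[Section 23]{HG}.

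Put $\zeta=\frac12(-1+e_1+e_2+e_3)$ and $\Pi=e_1-e_2$. Then $\Pi^2=-2$, $\Pi\zeta=\overline\zeta\Pi$, and $\Pi$ normalizes $\cO$. The module $\mathbb{D}$ has a basis $\omega_0,\eta_0$ with
\[
\zeta^*\omega_0=\zeta\omega_0,\qquad\zeta^*\eta_0=\overline\zeta\eta_0,\qquad\Pi^*\omega_0=-2\eta_0,\qquad\Pi^*\eta_0=\omega_0.
\]
By \cite[Section 23]{HG}, the period map restricts to an isomorphism from an $\cO_2^\times$-stable subdisc of $\cD$ onto the disc of lines spanned by $\omega_0+t\eta_0$ with $|t|\leq|2|$.

\subsection{Congruences for Hecke eigenvalues}
Hatada \cite{Ha} proved that
\begin{equation}\label{hatada}
a_\ell\equiv1+\ell\pmod 8\qquad\text{for all odd primes }\ell.
\end{equation}
In particular, $\lambda_3\equiv4\pmod8$. We need a sharper congruence for $\ell=5$. See \cite{Ru} for related results.

\begin{lemma}\label{five}
We have $\lambda_5\equiv6\pmod{32}$.
\end{lemma}

\begin{proof}
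For $|s|\leq2$, let $E_s$ be the curve in the above subdisc whose Hodge line is spanned by $\omega(s)=\omega_0+4s\eta_0$. Then $h(s):=f(E_s,\omega(s))$ is a non-zero power series which converges for $|s|\leq2$. For $\alpha=a+2b\Pi$ with $a,b\in\Z_2[\zeta]$ and $a$ a unit we have
\[
\alpha^*\omega(s)=(a+8\overline bs)\,\omega\Big(\frac{\overline as-b}{a+8\overline bs}\Big).
\]
The six elements $1\pm2e_j$ correspond to the pairs $(a,b)=(a_0,\zeta^\nu b_0)$ and $(\overline a_0,-\zeta^\nu b_0)$ for $\nu=0,1,2$, where $a_0=1+\frac23\sqrt{-3}$ and $b_0\overline b_0=\frac13$. Hence $Th=\lambda_5h$ for the operator
\[
Th(s):=5^k\sum_{(a,b)}(a+8\overline bs)^{-2k}\,h\Big(\frac{\overline as-b}{a+8\overline bs}\Big).
\]
It suffices to show that $T-6$ has operator norm at most $2^{-5}$ for the norm $\|\sum c_ms^m\|=\max|c_m|2^m$. Since $a\overline a=\frac73$, we have
\[
Ts^m=\Big(\frac{15}7\Big)^k s^m\sum_{(a,b)}\Big(\frac{\overline a}{a}\Big)^{m+k}\Big(1-\frac b{\overline as}\Big)^m\Big(1+\frac{8\overline bs}a\Big)^{-m-2k}.
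\]
The coefficient of $s^{m+j}$ is integral, and it vanishes unless $3\mid j$. For $j>0$ it is divisible by $8^j$. For $j=-3$ it is divisible by $4$, because the two kinds of pairs have opposite values of $b^3$ and $a_0\equiv\overline a_0\pmod4$. So the terms with $j\neq0$ have norm at most $2^{-5}\|s^m\|$.

Put $\epsilon=\overline a_0/a_0$, so that $\epsilon+\epsilon^{-1}=2-\frac{16}7$. The coefficient of $s^m$ is
\[
3\big(\epsilon^{m+k}+\epsilon^{-m-k}\big)\cdot\Big(\frac{15}7\Big)^k\sum_{i\geq0}\binom mi\binom{-m-2k}i\Big(-\frac87\Big)^i.
\]
The factor before the dot is $6+16(m+k)$ modulo $32$. The factor after it is $1+8(m+k)$ modulo $16$. Their product is $6$ modulo $32$.
\end{proof}

\begin{lemma}\label{two}
The number $\lambda_2$ is not an algebraic integer.
\end{lemma}

\begin{proof}
We first recall why $3\mid a_2$ \cite{Ha}. View modular forms as polynomials in the coefficients $A,B$ of $y^2=x^3+3Ax+B$. By V\'elu's formulas,
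\[
T_2g(A,B)=\tfrac12\sum_eg(-4A-5e^2,\,22B+42Ae),
\]
where $e$ runs through the roots of the cubic. The traces of $1,e,e^2$ are $3,0,-6A$. So $\frac13T_2$ preserves $\Z[\frac12][A,B]$, and $3\mid a_2$.

If $\lambda_2$ were an algebraic integer, then so would be $\lambda_2/3$. Its conjugates have absolute value at most $2\sqrt2/3<1$, so $a_2=0$. This is impossible by the following argument, compare \cite{CT}. If $a_2=0$, the filtered Frobenius module of $V_f$ at $2$ is isomorphic to its unramified quadratic twist. Hence every $\sigma\in\Gal(\Qb_2/\Q_2)$ which moves $\sqrt{-3}$ has trace $0$. We may choose such a $\sigma$ in the kernel of the $2$-adic cyclotomic character. Then \eqref{hatada} and Chebotarev's theorem show that its trace is $2$ modulo $8$, a contradiction.
\end{proof}

\section{The proof of Proposition~\ref{sphere}}\label{secsphere}

We show that, modulo the Hecke relations satisfied by the constant function, the difference of two point masses is killed by a small power of $2$. The proposition then follows by integrating $\Psi$.

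Write $g(v)=\rho_{1+2v}$. Multiplying quaternions gives
\begin{equation}\label{law}
g(v)g(v')=g\Big(\frac{v+v'+2v\times v'}{1-4v\cdot v'}\Big),\qquad g(v)\xi=\xi+\frac{4v\times\xi+8v\times(v\times\xi)}{1+4v\cdot v}.
\end{equation}
By the first formula, $U$ is a uniform pro-$2$ group with basis $g_j:=g(e_j)$. Its subgroup of $2^m$-th powers is $U_m:=g(2^m\Z_2^3)$, and $[U,U]\subset U_2$. Let $J$ be the augmentation ideal of $\Lambda:=\F_2[[U]]$. By \cite[Chapter 7]{DDMS},
\[
\gr_J\Lambda=\F_2[X_1,X_2,X_3],
\]
where $X_j$ is the symbol of $t_j:=g_j-1$. Since $U_2\subset1+J^4$, we also have
\begin{equation}\label{comm}
[J^a,J^b]\subset J^{a+b+2}.
\end{equation}

The $U$-orbits on $\mathcal{S}_n$ are the residue classes modulo $4$. Indeed, if $\xi$ and $\xi'=\xi+2^{m+2}\delta$ both lie on $\mathcal{S}_n$, then $\xi\cdot\delta$ is even. As $\xi$ is primitive, $\delta\equiv v\times\xi\pmod2$ for some $v$. Then $g(2^mv)\xi\equiv\xi'\pmod{2^{m+3}}$, and we can iterate. We denote the class of $(a,b,c)$ modulo $4$ by $\langle a,b,c\rangle$.

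For a compact open set $\Omega\subset\mathcal{S}_n$, let $M(\Omega)$ be the module of $\Z_2$-valued measures on $\Omega$, and let $\Mb(\Omega)$ be its reduction modulo $2$. The stabilizer of $\xi$ in $U$ is topologically generated by $\gamma:=g(\xi)$. Hence $\Mb(U\xi)=\Lambda/\Lambda(\gamma-1)$, and
\begin{equation}\label{grM}
\gr_J\Mb(U\xi)=\F_2[X_1,X_2,X_3]/(\xi_1X_1+\xi_2X_2+\xi_3X_3).
\end{equation}

Let $\theta=\rho_{e_1+e_2+e_3}$. This involution normalizes $U$ and acts trivially on $U/U_1$. A direct computation gives
\begin{equation}\label{T3}
T_3=\big(1+g(0,-1,1)+g(1,0,-1)+g(-1,1,0)\big)\theta,\qquad T_5=\sum_j(g_j+g_j^{-1}),
\end{equation}
and $\theta\xi\equiv-\xi+2(\xi_1+\xi_2+\xi_3)(1,1,1)\pmod4$. The operators $T_3$ and $T_5$ commute with signed permutations. They also commute with each other, since both products equal $T_{15}$.

A signed permutation moves any point of $\mathcal{S}_n$ into one of the sets $\Omega$ in the following table. Each $\Omega$ is stable under the listed group $W$ of signed permutations. We write $\iota$ for the antipodal map.
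\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{|c|c|l|c|c|}
\hline
n\bmod 8&\Omega&W&|W|&x\\
\hline\hline
3&\langle1,1,1\rangle&\text{permutations}&6&T_3-4\\
\hline
2,\ 6&\langle1,1,0\rangle,\ \langle1,1,2\rangle&\xi_1\leftrightarrow\xi_2,\ \ \xi_3\mapsto-\xi_3&4&\iota T_3-4\\
\hline
5&\langle1,2,0\rangle\cup\langle1,0,2\rangle&\text{signed permutations of }\xi_2,\xi_3&8&T_3-4\\
\hline
1&\langle1,0,0\rangle\text{ or }\langle1,2,2\rangle&\text{signed permutations of }\xi_2,\xi_3&8&T_3^2-16\\
\hline
\end{array}
\]
In each case put $y:=T_5-6$ and $M:=M(\Omega)$. The operators $x$ and $y$ act on $M$. They commute with each other and with $W$, and their images consist of measures of total mass $0$.

\begin{lemma}\label{free}
The module $M$ is free of rank $|W|$ over $R:=\Z_2[[x,y]]$.
\end{lemma}

\begin{proof}
We compute the symbols of $x$ and $y$ on $\gr_J\Mb$. Let $\sigma_1,\sigma_2,\sigma_3$ be the elementary symmetric polynomials in the $X_j$. By \eqref{law} we have $g(0,-1,1)\in g_1^2g_2^{-1}g_3U_2$, and so
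\[
g(0,-1,1)\equiv1+t_2+t_3+t_1^2+t_2^2+t_2t_3\pmod{J^3}.
\]
Adding the cyclic permutations, we see that the bracket in \eqref{T3} has symbol $\sigma_2$. The maps $\theta$ and $\iota$ induce the identity on the rings \eqref{grM}. Hence $x$ has symbol $\sigma_2^2$ in the last row and $\sigma_2$ in the others. In the third row it also exchanges the two orbits.

The ring $\Lambda/J^4$ is commutative by \eqref{comm}, and in it
\[
T_5=\sum t_j^2g_j^{-1}=\sum t_j^2+\sum t_j^3.
\]
So $y$ has symbol $\sigma_1^2$ in the last three rows. In the first row, $\sigma_1$ is zero in \eqref{grM}. There $\sum t_j^2\equiv(\gamma-1)^2\pmod{J^4}$. Since $\gamma$ fixes the point mass $\delta_\xi$, formula \eqref{comm} shows that $\gamma-1$ maps $J^m\Mb$ into $J^{m+3}\Mb$. Hence $y$ has symbol $\sum X_j^3$, which equals $\sigma_3$ modulo $\sigma_1$.

The ring \eqref{grM} is a polynomial ring in two variables. In the four rows, the pairs of symbols are
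\[
(\sigma_2,\sigma_3),\qquad(X_1^2,X_3^2),\qquad\big(X_2X_3,(X_2+X_3)^2\big),\qquad\big(X_2^2X_3^2,(X_2+X_3)^2\big).
\]
Each pair is coprime. Therefore $\gr_J\Mb$ is free over $\F_2[x,y]$, of rank $6$, $4$, $2\cdot4$ and $8$, respectively. Since $M$ is compact and has no $2$-torsion, any lift of a homogeneous basis is an $R$-basis of $M$.
\end{proof}

Put $M_0:=M/(xM+yM)$. This is a free $\Z_2$-module of rank $|W|$.

\begin{lemma}\label{torsion}
The module of coinvariants $(M_0)_W$ has rank one. Its torsion subgroup is killed by $2$ in the first three rows, and by $8$ in the last row.
\end{lemma}

\begin{proof}
In the first row we first divide $\Omega$ by the subgroup $A_3\subset W$. This replaces $M$ by a direct summand. Its rank is the dimension of the $A_3$-invariants of $\F_2[X_1,X_2,X_3]/(\sigma_1,\sigma_2,\sigma_3)$. Over $\F_4$ this ring is $\F_4[a,b]/(ab,a^3+b^3)$, where $A_3$ acts on $a$ and $b$ by its two non-trivial characters. So the invariants are spanned by $1$ and $a^3$. We may thus assume in all cases that $W$ is a $2$-group whose order is the rank of $M$.

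Choose $\xi\in\Omega$ with trivial stabilizer, and consider the map $R[W]\to M$ with $1\mapsto\delta_\xi$. It is injective modulo $2$. Otherwise its kernel modulo $2$ would contain a non-zero $W$-invariant element, that is, a multiple of $\sum_{h\in W}h$. But $\sum_h\delta_{h\xi}$ is a non-zero element of a free $\F_2[[x,y]]$-module. Comparing ranks, we see that $M$ becomes the regular representation over the fraction field of $R$. Hence each $h\neq1$ has trace $0$ on $M$, and therefore on $M_0$. This proves that $(M_0)_W$ has rank one.

Its torsion subgroup is the Tate cohomology group $\hat H^{-1}(W,M_0)$, which is killed by $|W|$. This settles the first and the last row. For the other two, suppose that a subgroup $W'\subset W$ acts freely on $\Omega$. Then $M$ is cohomologically trivial for $W'$. So is $M_0$, since $x,y$ is a regular sequence on $M$. By restriction and corestriction, $[W:W']$ kills $\hat H^{-1}(W,M_0)$. In the third row the rotation $(\xi_2,\xi_3)\mapsto(-\xi_3,\xi_2)$ generates such a subgroup of index $2$.

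In the second row, $U_1\backslash\Omega$ is a torsor under $\F_2^3/\F_2(1,1,0)$. The group $W$ acts trivially on this quotient of $\F_2^3$, so it acts on the torsor by translations. If one of them is non-trivial, we again obtain a subgroup of index $2$ which acts freely. Suppose that they are all trivial. By \eqref{T3}, both $x$ and $y$ vanish on $\F_2[U_1\backslash\Omega]$. This space has dimension $4$, so it equals $M_0/2M_0$. Hence the idempotents $\frac12(1\pm h)$ for $h\in W$ preserve $M_0$, and $M_0$ is a direct sum of $W$-modules of rank one. For these the claim is clear.
\end{proof}

We now prove Proposition~\ref{sphere}. Signed permutations normalize $U$, so it suffices to treat $\xi\in\Omega$. The restriction of $\Psi$ to $\Omega$ is non-zero. In the last row this holds because $T_3$ exchanges the two classes and $\lambda_3\neq0$. We scale $\Psi$ so that $\max_\Omega|\Psi|=1$.

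The total mass maps $(M_0)_W$ onto $\Z_2$. By Lemma~\ref{torsion} its kernel is the torsion subgroup. Hence, for $\xi,\xi'\in\Omega$,
\[
e\,(\delta_\xi-\delta_{\xi'})\in xM+yM+\sum_{h\in W}(h-1)M,
\]
where $e=2$ in the first three rows and $e=8$ in the last. We integrate $\Psi$ against this measure. The operators $x$ and $y$ act on $\Psi$ by scalars which are divisible by $8$. In the last row they are divisible by $32$, since $\lambda_3^2\equiv16\pmod{64}$. In all cases we obtain $\Psi(\xi)\equiv\Psi(\xi')\pmod4$. As one value of $\Psi$ on $\Omega$ is a unit, the proposition follows.

\section{The proof of Theorem~\ref{main} and Corollary~\ref{griff}}\label{secmain}

Let $K=\Q(\sqrt d)$, and let the conductor of $d$ be $2^mc$ with $c$ odd. The classes of $P$ and $Q$ differ by a square. So there is an ideal $\fa$ of $K$, which is a square and prime to $2d$, such that $E_Q\cong E_P^\fa$. Here $E^\fa:=E/E[\fa\cap\End(E)]$ is defined for all curves $E$ with CM by $K$ whose conductor has the form $2^jc$. We put
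\[
z^+(E):=z_f(E)+z_f(E^\fa),
\]
and we assume for a contradiction that $z^+(E_P)=0$.

The operation $E\mapsto E^\fa$ commutes with $2$-isogenies and with $\Gal(\Qb/K)$. So $z^+$ satisfies \eqref{zhecke} with $\ell=2$. In particular, if $z^+$ vanishes on one curve of a given conductor, then it vanishes on all of them.

\subsection{Reduction to odd conductor}

\begin{lemma}\label{odd}
We have $z^+(E)=0$ for all $E$ of conductor $c$.
\end{lemma}

\begin{proof}
Let $m\geq1$. Let $\mathbf z$ be the finite vector of the classes $z^+(E)$, where $E$ has conductor $2^jc$ with $j<m$. A $2$-isogeny raises $j$ by at most one, and $z^+$ vanishes in conductor $2^mc$. Hence \eqref{zhecke} reads $A\mathbf z=\lambda_2\mathbf z$ for an integral matrix $A$. By Lemma~\ref{two}, $A-\lambda_2$ is invertible.
\end{proof}

\subsection{The ordinary case}
Suppose that $2$ splits in $K$, and let $E$ have conductor $c$. Then $E$ is the canonical lift of its reduction. Let $t$ be a Serre--Tate coordinate on its residue disc, with curves $E_t$ and $E_1=E$. The curve $E_{-1}$ has conductor $2c$, and $(E_{-1})^\fa=(E^\fa)_{-1}$. The next lemma is a variant of the computation in \cite[Section 3]{BDP}.

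\begin{lemma}\label{ord}
There is a constant $c_k\neq0$ such that $G(E):=c_k^{-1}\big(\Phi(E)-\Phi(E_{-1})\big)$ satisfies $G(E)\equiv j(E)^{-1}\pmod2$.
\end{lemma}

\begin{proof}
By \cite{Ka2}, a trivialization of the formal group gives a basis $\omega,\eta$ of $H^1_{\mathrm{dR}}$ on the disc with $\langle\omega,\eta\rangle=1$, $\nabla\omega=\eta\,dt/t$ and $\nabla\eta=0$. Here $\omega$ spans the Hodge line and $\eta$ spans the unit root line. At $t=\pm1$ these are the eigenlines of $K$.

Write $F=\sum F_j\omega^{w-j}\eta^j$, and put $h(t)=f(E_t,\omega)$ and $\vartheta=t\,d/dt$. By Lemma~\ref{coleman} we have $\vartheta F_0=h$ and $\vartheta F_j=-(w-j+1)F_{j-1}$. Hence
\[
\vartheta^kF_{k-1}=\tfrac12c_kh,\qquad \Phi(E_{\pm1})=F_{k-1}(\pm1),
\]
with a non-zero integer $c_k$. The series $h$ has integral coefficients in $t-1$, so $h(t)=\int_{\Z_2}t^u\,d\mu(u)$ for a measure $\mu$. Put
\[
H(t):=\int_{\Z_2^\times}u^{-k}t^u\,d\mu(u)=\lim_{\nu\to\infty}\vartheta^{2^\nu-k}h(t).
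\]
Then $H$ is odd in $t$, and $\vartheta^kH=\frac12(h(t)-h(-t))$. The odd function $F_{k-1}(t)-F_{k-1}(-t)-c_kH(t)$ is killed by $\vartheta^k$. So it is a polynomial in $\log t$, hence even, hence zero. Thus $G(E)=H(1)$.

On $2$-adic modular functions, $\vartheta$ corresponds to $q\,d/dq$, see \cite[Chapter V]{Ka1} and \cite{Ka2}. For $\nu\geq1$, the congruences \eqref{hatada} give
\[
\Big(q\frac d{dq}\Big)^\nu f\equiv\sum_{n\text{ odd}}a_nq^n\equiv\sum_{n\geq1\text{ odd}}q^{n^2}\equiv\Delta\equiv\frac{\Delta}{E_4^3}=\frac1j\pmod2.
\]
The $q$-expansion principle now yields $H(1)\equiv j(E)^{-1}\pmod2$.
\end{proof}

Two of the three curves which are $2$-isogenous to $E$ have conductor $c$, and the third has conductor $2c$. By Lemma~\ref{odd} and \eqref{zhecke}, $z^+$ therefore vanishes in conductor $2c$ as well. Lemma~\ref{coleman}~(3) gives
\[
G(E)+G(E^\fa)=0.
\]
By Lemma~\ref{ord}, the curves $E$ and $E^\fa$ have isomorphic reductions. Both are canonical lifts, so $E\cong E^\fa$ and $2G(E)=0$. But $G(E)$ is a unit, a contradiction.

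\subsection{The supersingular case}
Suppose that $2$ does not split in $K$. Let $d_0$ be the discriminant of the order of conductor $c$. Put $n=|d_0|$ if $d_0$ is odd, and $n=|d_0|/4$ otherwise. Then $n\equiv3\pmod8$ if $2$ is inert, and $n\equiv1,2\pmod4$ if $2$ is ramified.

We use the notation of Section~\ref{secss}. For $\xi\in\mathcal{S}_n$ let $\cO_\xi\subset\cO_2$ be the ring of integers of $\Q_2(\xi)$. Let $\cZ(\xi)$ be the set of $E\in\cD$ to whose formal group $\cO_\xi$ lifts. By the theory of canonical lifts \cite{Gr}, it contains one point for each embedding $\cO_\xi\to\Qb_2$ which lifts the action on the tangent space of $E_0$. So it has one element in the inert case and two in the ramified case. For $E\in\cZ(\xi)$ the Hodge line is an eigenline of $\xi^*$. We define $\Phi(E)$ as in Lemma~\ref{coleman}~(3), using the two eigenlines of $\xi^*$, and we put
\[
\Psi_0(\xi):=\sum_{E\in\cZ(\xi)}\Phi(E),\qquad\Psi(\xi):=\Psi_0(\xi)+\Psi_0(\rho_\Pi\xi).
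\]

We have $\cZ(\rho_\alpha\xi)=\alpha\cZ(\xi)$ for $\alpha\in\cO_2^\times$. Hence $\Psi_0$ is continuous, even, and invariant under $\cO^\times$. The maps $\iota$, $\rho_\Pi$ and $\rho_\alpha$ for $\alpha\in\cO^\times$ generate all signed permutations, so $\Psi$ is invariant under these. As $\alpha$ runs through the elements defining $T_\ell$, its kernel runs through the subgroups of $E_0$ of order $\ell$. So Lemma~\ref{coleman}~(1) gives $T_\ell\Psi=\lambda_\ell\Psi$ for $\ell=3,5$. It remains to exclude that the terms of $\Psi$ cancel identically.

\begin{lemma}\label{nonzero}
The function $\Psi$ is not identically zero.
\end{lemma}

\begin{proof}
We work near a point $\xi_0\in\mathcal{S}_n$. Choose a basis $\epsilon_1,\epsilon_2$ of $\mathbb{D}\otimes\Qb_2$ with $\langle\epsilon_1,\epsilon_2\rangle=1$, where $\epsilon_2$ is not an eigenvector of $\xi_0^*$. Put $\omega_u=\epsilon_1+u\epsilon_2$. Let $\omega_u$ and $\omega_v$ be the eigenvectors of $\xi^*$ for $\sqrt{-n}$ and $-\sqrt{-n}$. Then $(u,v)$ are local coordinates on the quadric $N(\xi)=n$ over $\Qb_2$. So an analytic function of $(u,v)$ which vanishes on $\mathcal{S}_n$ near $\xi_0$ is zero.

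For $E\in\cZ(\rho_\Pi\xi)$ we replace the Hodge line and $F(E)$ by their images under $\Pi^*$ and $2^{1-k}\Pi^*$. Then every term of $\Psi(\xi)$ has Hodge line spanned by $\omega_u$ or by $\omega_v$. Extend the cup product to symmetric powers by $\langle a^w,b_1\cdots b_w\rangle=\prod\langle a,b_j\rangle$. The period map is \'etale. So, up to a non-zero constant depending only on $k$, a term with Hodge line $\omega_u$ contributes to $(v-u)^{k-1}\Psi$ an analytic function
\[
\big\langle F(u),\omega_u^{k-1}\omega_v^{k-1}\big\rangle,\qquad\text{where}\quad F'(u)=h(u)\,\omega_u^w.
\]
By Lemma~\ref{coleman}~(2) we have $h(u)=f(E,\omega_u)$ for $E\in\cZ(\xi)$. For $E\in\cZ(\rho_\Pi\xi)$ we have $h(u)=2^{-k}f(E,\omega')$, where $\Pi^*\omega'=\omega_u$. Since $\langle\omega_u,\omega_u\rangle=0$, we find
\[
\partial_u^k\big\langle F(u),\omega_u^{k-1}\omega_v^{k-1}\big\rangle=(k-1)!\,(v-u)^{k-1}h(u).
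\]
A term with Hodge line $\omega_v$ contributes a polynomial in $u$ of degree less than $k$. Thus, if $\Psi=0$, the functions $h$ belonging to the terms with Hodge line $\omega_u$ add up to zero.

In the inert case, conjugation by $\Pi$ is non-trivial on $\cO/\Pi=\F_4$. So the two terms of $\Psi$ have different Hodge lines. We get $h=0$, which is absurd.

In the ramified case two terms have Hodge line $\omega_u$. One of them comes from a curve $E\in\cZ(\xi)$. Let $C$ be the kernel of a uniformizer of $\cO_\xi$ on its formal group. The isogeny $E\to E/C$ lifts $\Pi$, and $E/C\in\cZ(\rho_\Pi\xi)$ gives the other term. Hence $f(E,\omega)+2^{-k}f(E/C,\omega')=0$, with $\varphi_C^*\omega'=\omega$, at infinitely many points of $Y_0(2)$. This means that $f(\tau)+2^kf(2\tau)=0$ identically, which contradicts $a_1=1$.
\end{proof}

By \eqref{hatada} and Lemmas~\ref{five} and~\ref{nonzero}, Proposition~\ref{sphere} applies to $\Psi$. Take a curve of conductor $c$ and identify its reduction with $E_0$. Its endomorphism $\sqrt{-n}$ reduces to a point $\xi\in\mathcal{S}_n\cap\cO$. Since $c$ is odd, the curve lies in $\cZ(\xi)$. By the Serre--Tate theorem, every curve in $\cZ(\xi)$ or in $\cZ(\rho_\Pi\xi)$ has endomorphism ring isomorphic to $\Q(\xi)\cap\cO$. So all of them have conductor $c$.

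View $\fa$ as an ideal of $\Q(\xi)\cap\cO$, and write $\cO\fa=\cO\alpha$ with $\alpha\in1+2\cO$. The norm of $\alpha$ is an odd square. So $\alpha$ has odd real part and even imaginary coordinates, and $\rho_\alpha\in U$. The curves contributing to $\Psi(\rho_\alpha\xi)$ are obtained from those contributing to $\Psi(\xi)$ by $E\mapsto E^\fa$ or $E\mapsto E^{\overline\fa}$. Lemma~\ref{odd} gives
\[
z_f(E^\fa)=z_f(E^{\overline\fa})=-z_f(E).
\]
Hence $\Psi(\rho_\alpha\xi)=-\Psi(\xi)$ by Lemma~\ref{coleman}~(3). Since $-1\not\equiv1\pmod4$, this contradicts Proposition~\ref{sphere}. Theorem~\ref{main} is proved.

\subsection{Algebraic equivalence}
Corollary~\ref{griff} follows by an argument of Bloch \cite{Bl}. The condition on $k$ means that there is an eigenform $f\in S_{2k}$. Suppose that a non-zero multiple of $Z_P$ is algebraically equivalent to zero. Then it is the image under a correspondence of a divisor of degree zero on a curve $X$, all defined over a number field. So $z_f(P)$ is the image of a class under a Galois equivariant map $H^1(X_{\Qb},\Qb_2(1))\to V_f(k)$. The Hodge--Tate weights of the source are $0$ and $1$, while those of the target are $k$ and $1-k$. So this map is zero, contrary to Theorem~\ref{main}.

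\section{The proof of Theorem~\ref{periods}}

We may assume that $P=[a,b,c]$ is primitive. The form $P':=[a,-b,c]$ lies in the same genus. For a cusp form $g$ and a normalized eigenform $f$ of weight $2k$ we put
\[
I_g(P):=\int_{\tau_P}^{i\infty}g(z)P(z,1)^{k-1}dz,\qquad\nu_f:=i\,\frac{I_f(P)+I_f(P')}{r_0(f)},\qquad\beta_{n,f}:=\frac{r_n(f)r_0(f)}{\langle f,f\rangle}.
\]
Here $r_0(f)\neq0$, and $\beta_{n,f}$ is algebraic for odd $n$ by \cite{KZ}.

\begin{lemma}\label{formula}
There is a constant $C\in\Q^\times$ such that $r_n(f_{k,P})-C\sum_f\beta_{n,f}\nu_f\in\Q$ for all odd $n$.
\end{lemma}

\begin{proof}
Let
\[
\mathcal E_g(\tau)=\frac{(-2\pi i)^{2k-1}}{w!}\int_\tau^{i\infty}g(z)(z-\tau)^wdz
\]
be the Eichler integral, and let $\mathcal{R}$ be the iterated Maass raising operator from weight $2-2k$ to weight $0$. By Proposition~2.1, Theorem~5.1 and Lemma~5.3 of \cite{LS}, there is a constant $C'\in\Q^\times$ such that, for all odd $n$,
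\[
r_n(f_{k,P})-C'\pi^{1-2k}|d|^{\frac{k-1}2}\,\mathrm{Re}\big(\mathcal{R}\,\mathcal E_{R_n}(\tau_P)\big)\in\Q.
\]
If a pole lies on the imaginary axis, the local polynomial in that formula is replaced by the mean of its two boundary values \cite[Theorem 1.3]{LS}. This only affects the rational term.

For $v=\mathrm{Im}(\tau)$ we have
\[
\mathcal{R}(z-\tau)^w=\frac{w!}{(k-1)!}(-v)^{1-k}(z-\tau)^{k-1}(z-\overline\tau)^{k-1}.
\]
Moreover, $P(z,1)=\frac{\sqrt{|d|}}{2v}(z-\tau)(z-\overline\tau)$ at $\tau=\tau_P$. So the second term above is a non-zero rational multiple of $\mathrm{Re}(iI_{R_n}(P))$. Now use $\overline{I_f(P)}=-I_f(P')$ and $R_n=\sum_fr_n(f)f/\langle f,f\rangle$.
\end{proof}

Grothendieck's period conjecture \cite[Chapter 13]{HM} states that the period matrix of a Nori motive over $\Qb$ is a generic point of a torsor under the motivic Galois group. Fix an isomorphism $\Qb_2\cong\C$ over $\Qb$. Let $\mathcal G$ be the Zariski closure of the image of a sufficiently small open subgroup of $\Gal(\Qb/\Q)$, acting on the Betti realization through the $2$-adic one. It lies in the motivic Galois group. Hence the conjecture implies the following statement, which is all that we use.
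\begin{quote}
(P)\quad Every polynomial relation over $\Qb$ between periods $\int_\gamma\omega$ remains true if all cycles $\gamma$ are replaced by $g\gamma$, for any $g\in\mathcal G(\C)$.
\end{quote}

\begin{lemma}\label{indep}
Assume \emph{(P)}. Then the numbers $\nu_f$, for all normalized eigenforms $f$ of all weights, are algebraically independent.
\end{lemma}

\begin{proof}
Let $S$ be the image of $\{\tau_P,\tau_{P'}\}$ in $Y_1(5)$. Consider the motive $H^1_c(Y_1(5)\setminus S,\cV)$ with coefficients in $\Qb$. Pull it back to the motive $\mathcal M_f$ of $f$, and push it out along $p_{E_P}+p_{E_{P'}}$. We obtain an extension
\[
0\to\Qb(1-k)\to\mathcal N_f\to\mathcal M_f\to0.
\]
By \eqref{ext}, the class of its $2$-adic realization is $\pm(z_f(E_P)+z_f(E_{P'}))$. By Theorem~\ref{main} it does not split over any number field. The chain
\[
\gamma=[\tau_P,i\infty)\otimes P^{k-1}+[\tau_{P'},i\infty)\otimes P'^{\,k-1}
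\]
defines a functional on the Betti realization of $\mathcal N_f$ which is non-zero on $\Qb(1-k)$. The integral of $\omega_f$ over $\gamma$ is a non-zero rational multiple of $(2\pi i)^{2k-1}(I_f(P)+I_f(P'))$. Likewise, $(2\pi i)^{2k-1}ir_0(f)$ is a period of $\mathcal M_f$.

We now argue as in Kummer theory. Let $\mathcal G$ be the group attached to a finite direct sum of the $\mathcal N_f$. Let $\mathcal G^u$ be the kernel of its action on the pure subquotients, so that $\mathcal G/\mathcal G^u$ is reductive. Then $\mathcal G^u$ is a subrepresentation of
\[
\bigoplus_f\Hom(V_f,\Qb_2(1-k))=\bigoplus_fV_f(k).
\]
Eigenforms of level one have no complex multiplication and are not twists of each other. So the summands are irreducible and pairwise non-isomorphic on every open subgroup \cite{Ri}. Hence $\mathcal G^u$ is the sum of some of them. If the summand of $f$ were missing, then the realization of $\mathcal N_f$ would be a representation of $\mathcal G/\mathcal G^u$, and it would split. So $\mathcal G^u$ is the full sum.

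The group $\mathcal G^u$ fixes the periods of the $\mathcal M_f$. It adds to $\gamma$ an arbitrary complex functional on $\mathcal M_f$, independently for each $f$. So it translates the vector $(\nu_f)_f$ by an arbitrary complex vector. By (P), a polynomial over $\Qb$ which vanishes at $(\nu_f)_f$ vanishes identically.
\end{proof}

By the Eichler--Shimura theorem \cite{KZ}, the $R_n$ with $n$ odd span $S_{2k}$, and the space of linear relations between them is defined over $\Q$. The first fact shows that the matrix $(\beta_{n,f})$ has rank $\dim S_{2k}$. By Lemma~\ref{formula}, the odd periods of $f_{k,P}$ therefore generate the same field over $\Qb$ as the numbers $\nu_f$ with $f\in S_{2k}$. Now Lemma~\ref{indep} gives part (1) of Theorem~\ref{periods}. The second fact shows that the relations \eqref{LSrel} define an affine space of dimension $\dim S_{2k}$. It contains the vector of odd periods, which is a generic point of it by part (1). This proves part (2).

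\end{document}
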